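\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
{\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{notation}[definition]{Notation}
\newtheorem{remark}[definition]{Remark}}
\newtheorem{prop}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{thm}[definition]{Theorem}
\newtheorem{cor}[definition]{Corollary}
\renewcommand\theenumi{\alph{enumi}}
\renewcommand\labelenumi{\rm\theenumi)}
\newcommand{\cA}{\mathcal A}\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}\newcommand{\cH}{\mathcal H}\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}\newcommand{\cN}{\mathcal N}\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}\newcommand{\sX}{\mathsf X}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\N}{\mathbb N}\newcommand{\Z}{\mathbb Z}
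\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\Cl}{Cl}\DeclareMathOperator{\ev}{ev}

\begin{document}

\begin{center}
{\Large\bf The Baum-Connes map of an arbitrary singular foliation}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}\noindent
We define a topological $K$-theory group and a Baum-Connes map, with coefficients, for every singular foliation. The map is the classical one on the Hausdorff pieces of the holonomy groupoid, and it is characterized by a going-down principle to the compact subgroups of the isotropy groups. We prove that it is an isomorphism for all amenable singular foliations, and also under a Haagerup condition on the strata. No decomposition by Lie groupoids and no Hausdorff assumption is needed.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

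Let $(M,\cF)$ be a singular foliation. Androulidakis and Skandalis attached to it a holonomy groupoid $G$ and a full $C^*$-algebra $C^*(M,\cF)$ \cite{AS1}. In \cite{AS} they built an assembly map for this algebra under three assumptions. The foliation has a \emph{nice decomposition}, so that near each stratum of some filtration it is given by a Lie groupoid. These Lie groupoids are Hausdorff. Their classifying spaces for proper actions are manifolds. The map was shown to be an isomorphism when these Lie groupoids are amenable. We remove the three assumptions, and relax amenability.

\subsection{Some examples}

The following foliations show what a general theory has to deal with.
\begin{enumerate}
\item The foliation given by any action of an amenable connected Lie group. Already for flows, non-Hausdorff groupoids appear.
\item The suspension of a smooth minimal action of Thompson's group on the circle. It is regular and amenable. Its holonomy groupoid is not Hausdorff, and minimality leaves no way to decompose it.
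\item The action of $SL(n,\R)$ on $\R^n$. For $n\ge3$ property (T) prevents the full assembly map from being an isomorphism.
\end{enumerate}

\subsection{The left hand side}

Let $\Pi_x$ be the set of absolutely continuous probability measures on $G^x$. For a Hausdorff groupoid, these sets form a model of the classifying space for proper actions. For a singular foliation the $L^1$-distance on $\Pi_x$ is only upper semicontinuous in $x$. This is enough to define a $C_0(M)$-algebra by generators and relations.

We take odd self-adjoint unitaries $c_n(\nu)$, for $n\in\N$ and $\nu\in\Pi_x$, which anticommute for different $n$ and satisfy $\|c_n(\nu)-c_n(\nu')\|^2\le\|\nu-\nu'\|$. They generate a $G$-algebra $N$. Let $\cS$ be $C_0(\R)$ graded by parity, and let $\alpha:\Lambda\to C_0(M)\otimes\cS$ be the mapping cone of $C_0(M)\otimes\cS\to\cS\otimes N$. For a $G$-algebra $A$ we put
$$K_*^{top}(G;A)=K_{*+1}\big((A\otimes\Lambda)\rtimes G\big),$$
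and $\alpha$ induces $\mu:K_*^{top}(G;A)\to K_*(A\rtimes G)$. For $A=C_0(M)$ the target is $K_*(C^*(M,\cF))$.

\subsection{The main result}

Call a morphism $A\to A'$ of $G$-algebras a \emph{weak equivalence} if $K_*(A_x\rtimes K)\to K_*(A'_x\rtimes K)$ is bijective for every $x\in M$ and every compact subgroup $K\subset G_x^x$.

\begin{thm}\label{main}
Let $(M,\cF)$ be any singular foliation.
\begin{enumerate}
\item The functor $K_*^{top}(G;\cdot)$ has six-term exact sequences and commutes with inductive limits, compatibly with $\mu$.
\item For algebras over a Hausdorff piece $Y$, $\mu$ is naturally isomorphic to the classical full assembly map of the groupoid $G_Y$.
\item The functor $K_*^{top}(G;\cdot)$ inverts weak equivalences. Every natural transformation to $K_*(\cdot\rtimes G)$ from a homology theory with this property factors uniquely through $\mu$.
\item Let $M$ be the union of saturated open sets $\emptyset=\Omega_{-1}\subset\Omega_0\subset\Omega_1\subset\cdots$. Assume that each $\Omega_j\setminus\Omega_{j-1}$ is amenable or satisfies the Haagerup condition. Then $\mu$ is an isomorphism for every $A$, and it is induced by an $E$-equivalence. Moreover $C^*(M,\cF)$ is $E$-equivalent to a commutative $C^*$-algebra.
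\end{enumerate}
\end{thm}

Hausdorff pieces (Definition \ref{piece}) include the leaves and the strata of any nice decomposition by Hausdorff groupoids. Amenability is meant in the Borel sense (Definition \ref{amen}). The Haagerup condition (Definition \ref{haag}) asks for a-T-menable isotropy groups and for a Borel function of negative type which is proper along the leaves. Part (d) applies to every foliation covered by \cite[Thm.~0.1(b)]{AS}, and to examples (a) and (b).

With our model the isomorphism is easy in the amenable case. Most of the work goes into (b) and (c), which show that the model is the right one. Together, (c) and (d) give a statement which mentions no left hand side: under the hypothesis of (d), a weak equivalence induces an isomorphism on the $K$-theory of crossed products.

We deal with full $C^*$-algebras only. We do not identify our group directly with the telescopic group of \cite{AS} outside the range where both assembly maps are isomorphisms; see Remark \ref{telescope} for a uniqueness statement.

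\paragraph{Earlier work.} For Hausdorff groupoids, the isomorphism in the amenable and a-T-menable cases is Tu's theorem \cite{Tu2}. Mohsen \cite{Moh} replaces $G$ by a locally compact blow-up groupoid, which changes the $C^*$-algebra. Mart\'inez \cite{Mar} defines an assembly map for non-Hausdorff \'etale groupoids, and leaves its bijectivity to future work. Going-down principles are known for groups \cite{CEO} and for Hausdorff \'etale groupoids \cite{BP,Mao}. Part (c) follows the point of view of Meyer and Nest \cite{MN}.

The analysis in \S\ref{sec:dirac} is that of Higson, Kasparov and Trout \cite{HKT,HK}, applied to linear actions which need not be proper; the presentation by generators is close to \cite{GWY}. The convex spaces of \S\ref{sec:leaves} are inspired by the Hausdorff covers of \cite{KhS,BGHL} and by Higson's argument in \cite{Hig}. The passage from Borel to continuous data by convexity comes from Renault \cite{Ren}.

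\paragraph{Structure of the paper.}
\begin{itemize}
\item Section \ref{sec:prel} fixes the framework.
\item Section \ref{sec:lhs} constructs the left hand side and treats amenable spaces.
\item Section \ref{sec:dirac} gives a Dirac construction for fields of Hilbert spaces.
\item Section \ref{sec:leaves} produces such fields, and reduces questions on the resulting algebras to single leaves.
\item Section \ref{sec:proof} proves Theorem \ref{main}, and section \ref{sec:ex} returns to the examples.
\end{itemize}

\begin{notation}
Locally compact spaces are second countable and $C^*$-algebras are separable. Algebras may be $\Z/2$-graded, and $B^\flat$ is $B$ with the trivial grading. The coefficient algebras $A$ are trivially graded. Tensor products are maximal and graded, and are taken over $M$ when both factors are $C_0(M)$-algebras. Crossed products and $K$-theory ignore gradings. We also write $\cS$ for $C_0(M)\otimes\cS$, and $\sX$ for the odd unbounded multiplier $x\mapsto x$ of $\cS$.
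\end{notation}

\section{Algebras over the holonomy groupoid}\label{sec:prel}

\subsection{Charts and $G$-spaces}

A \emph{chart} is a bisubmersion $(V,t,s)$ adapted to the path holonomy atlas. It comes with a map $q:V\to G$. We put $V^x=t^{-1}(x)$, $V_x=s^{-1}(x)$ and $V_Y=t^{-1}(Y)$. Open subsets, countable disjoint unions, inverses and compositions of charts are charts. We fix a chart $U$ with $q(U)=G$. We use the following facts from \cite{AS1,Deb}; see also \cite[\S4.1]{AS}.
\begin{itemize}
\item[(C1)] Each $G^x$ is a manifold and $q:V^x\to G^x$ is a submersion. The restriction of $G$ to a leaf is a transitive Hausdorff Lie groupoid.
\item[(C2)] If $u\in V$ and $u'\in V'$ have the same image, there is a smooth map from a neighborhood of $u$ to $V'$ which sends $u$ to $u'$ and commutes with $q$. Through each $u$ passes a bisection; its local diffeomorphism preserves $\cF$ and each leaf.
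\item[(C3)] Each $\gamma\in G^x$ lies in the image of a chart $V'$ which is \emph{minimal at $x$}, meaning that $q$ is injective on $V'^x$. If $u'\in V'^x$, the map in (C2) is then a submersion near $u$.
\end{itemize}
In particular, the image in $G$ of a compact subset of a chart is contained in $q(C)$ for some compact $C\subset U$.

A \emph{$G$-space} is a locally compact space $W$ with a continuous anchor $p:W\to M$ and an action of $G$ such that $(u,w)\mapsto q(u)w$ is continuous on $U\times_{s,p}W$. This map is open, so open sets have open saturations. A \emph{$G$-algebra} is a $C_0(M)$-algebra $B$ with an action of $G$ on its fibers which defines an isomorphism $s^*B\to t^*B$ over $U$ \cite[\S4.2]{AS}. It is \emph{over $W$} if its $C_0(M)$-structure comes from an even equivariant $C_0(W)$-structure. In that case $B_E$ denotes the subquotient attached to an invariant locally closed set $E\subset W$.

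\subsection{Crossed products and Hausdorff pieces}

The crossed product $B\rtimes G$ is defined by inserting coefficients in the construction of \cite[\S4]{AS1}. One takes compactly supported continuous half-densities on $U$ with values in $t^*B$. One identifies those obtained from a common section by integration along submersions of charts, and forms the enveloping $C^*$-algebra for the quotient $L^1$-norm. Thus $C_0(M)\rtimes G=C^*(M,\cF)$.

The algebra $B$ acts by multipliers on the $L^1$-algebra. The usual arguments for groups (approximate units, and Dini's theorem for the norms) therefore apply. They show that $B\mapsto B\rtimes G$ is exact, commutes with inductive limits and with tensoring by algebras with trivial action, and sends full invariant corners to full corners.

\begin{definition}\label{piece}
Let $Y$ be a locally closed saturated subset of $M$, or a leaf with its manifold topology. Give $G_Y$ the quotient topology of $U\times_MY$. We call $Y$ a \emph{Hausdorff piece} if $G_Y$ is Hausdorff and is covered by the images of charts $V$ for which $q$ is injective on $V_Y$.
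\end{definition}

By (C2) these $V_Y$ are then embedded as open subsets, so $G_Y$ is a locally compact groupoid with a Haar system. Every leaf is a Hausdorff piece. So is $Y$ whenever $G_Y$ is the restriction of a Hausdorff Lie groupoid which defines $\cF$ near $Y$.

\begin{lemma}
If $B$ is over a Hausdorff piece $Y$, then $B\rtimes G$ is the usual full crossed product $B\rtimes G_Y$.
\end{lemma}
\begin{proof}
Sections with compact support in $U_Y$ are dense, and integration along $q$ maps them onto $C_c(G_Y;t^*B)$. Suppose a section has image $0$. By a partition of unity on $G_Y$ we may assume that it is supported over $q(V_Y)$, with $V$ as in the definition. By (C3) it is identified with a section on $V$, which must be $0$. So the two convolution algebras agree.

An $L^1$-bounded representation is continuous for the inductive limit topology, hence is the integrated form of a covariant representation of $G_Y$ \cite{MW}. Conversely, integrated forms are $L^1$-bounded by the Cauchy-Schwarz inequality.
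\end{proof}

Let $K\subset G_x^x$ be a closed subgroup and $B$ a $K$-algebra. Let $\Ind_K^GB$ be the algebra of $K$-equivariant continuous maps $G_x\to B$ whose norm lies in $C_0(G_x/K)$. Every $G$-algebra over $G_x/K$ has this form. By the lemma and the equivalence theorem \cite{MW},
\begin{equation}\label{green}
(A\otimes\Ind_K^GB)\rtimes G\quad\text{is Morita equivalent to}\quad(A_x\otimes B)\rtimes K.
\end{equation}

\subsection{Homology theories}

A \emph{homology theory}, or just \emph{theory}, is a homotopy invariant functor $F$ from $G$-algebras to $\Z$-graded abelian groups with three properties. It has natural long exact sequences. It commutes with sequential inductive limits. It inverts the inclusion $eBe\to B$ for every full even invariant projection $e$ in the multiplier algebra of $B$.

Theories $\Phi$ on ungraded $C^*$-algebras are defined in the same way, and each gives a theory $\Phi(\cdot\rtimes G)$. If $F$ is a theory, so are $B\mapsto F(B'\otimes B)$ and $B\mapsto F(B^\flat)$.

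A morphism is an \emph{equivalence} if every theory inverts it. An algebra is \emph{null} if every theory vanishes on it. A \emph{zigzag} is a formal composite of morphisms and inverses of equivalences. Two zigzags are regarded as equal if they agree in every theory. Zigzags can be tensored with algebras and with one another, and they commute with natural transformations between theories. Retracts are understood with respect to zigzags. For instance $\cS$ is a retract of $\cS\otimes\cS$, by $\Delta(f)=f(\sX\otimes1+1\otimes\sX)$ and $\ev_0\otimes1$.

Let $\phi_r:B\to B'$, $r\ge0$, be a point-norm continuous path of graded $C_0(M)$-linear $*$-homomorphisms. We call it \emph{asymptotically equivariant} if $s^*\phi_r$ and $t^*\phi_r$ intertwine the actions up to an error which tends to $0$ on each element of $s^*B$. Then
$$\{(b,y)\in B\oplus C_b([0,\infty),B');\ y_r-\phi_r(b)\to0\}$$
is a $G$-algebra. It maps onto $B$ with contractible kernel, and to $B'$ by evaluation at $0$. So $(\phi_r)$ defines a zigzag from $B$ to $B'$. A path with values in $B'[0,1]$ gives the same zigzag at both ends.

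Fix a theory $F$ and an algebra $B$ over $W$. Call an invariant locally closed set $E\subset W$ \emph{negligible} if $F(B_{E'})=0$ for all invariant locally closed $E'\subset E$.

\begin{lemma}\label{negl}
The space $W$ is negligible in each of the following cases.
\begin{enumerate}
\item Every nonempty closed invariant set contains a nonempty relatively open negligible set.
\item There is a continuous invariant map from $W$ to a manifold, with negligible fibers.
\end{enumerate}
\end{lemma}
\begin{proof}
a) By exactness and continuity, a countable union of open negligible sets is negligible. So there is a largest one. If it were not $W$, the hypothesis and exactness would enlarge it.

b) It suffices to show $F(B)=0$, since the hypothesis passes to invariant locally closed subsets. Embed the manifold in a cube. Treating one coordinate at a time, we may assume that the map takes values in $[0,1]$. By continuity, a class in $F(B)$ vanishes over each interval $I_j$ of a fine subdivision. Since $F$ vanishes over the division points, $F(B)=\bigoplus_jF(B_{I_j})$. So the class is $0$.
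\end{proof}

\section{The left hand side}\label{sec:lhs}

\subsection{Kernels and amenability}

We give $\Pi_x$ the total variation distance. The groupoid acts isometrically on the sets $\Pi_x$ by left translation. Let $p:W\to M$ be a continuous map from a locally compact space. A \emph{kernel on $W$} is a family $m^w=q_*\omega^w\in\Pi_{p(w)}$, where $\omega$ is a continuous family of probability densities on the fibers $V^{p(w)}$ of a chart, with support proper over $W$.

Kernels form a convex set; they can be pulled back, and glued by partitions of unity. We fix a sequence $(m_i)$ of kernels on $M$ whose values are dense in every $\Pi_x$. If $m$ is a kernel on $W$, then $(u,w)\mapsto q(u)m^w$ is a kernel on $U\times_{s,p}W$ for the anchor $t(u)$. To see this, cut $U\circ V$ into pieces which map to minimal charts, and integrate along these maps.

\begin{lemma}\label{usc}
If $m,m'$ are kernels on $W$, then $w\mapsto\|m^w-m'^w\|$ is upper semicontinuous.
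\end{lemma}
\begin{proof}
Near $w_0$ write $m^w-m'^w=q_*\omega^w$, where $\omega$ is a continuous family of signed densities supported in a compact subset $C$ of a chart $V$. Put $x=p(w_0)$. Choose finitely many $\chi_k\in C_c(G^x)_+$ with sum $1$ on $q(C\cap V^x)$, each supported in the image of a chart $V_k$ minimal at $x$. By (C3) there are finitely many submersions $\varphi_{kl}:O_{kl}\to V_k$ commuting with $q$, with $O_{kl}\subset V$ open, and functions $\chi_{kl}\in C_c(O_{kl})$ such that $\sum_l\chi_{kl}=\chi_k\circ q$ on $C\cap V^x$. Put
$$\omega_k^w=\sum_l(\varphi_{kl})_*(\chi_{kl}\omega^w)\quad(k\ge1),\qquad\omega_0^w=\Big(1-\sum_{k,l}\chi_{kl}\Big)\omega^w.$$
Then $\|q_*\omega^w\|\le\sum_{k\ge0}\|\omega_k^w\|$, and the right hand side is continuous in $w$. At $w_0$ we have $\omega_0^{w_0}=0$, and $\|\omega_k^{w_0}\|=\|\chi_k\,q_*\omega^{w_0}\|$ because $q$ is injective on $V_k^x$. So equality holds at $w_0$.
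\end{proof}

In particular, every kernel on $W$ is locally uniformly approximated by the pull-backs of the $m_i$. Call a family $\nu^w\in\Pi_{p(w)}$ \emph{Borel} if the functions $w\mapsto\|\nu^w-m_i^{p(w)}\|$ are Borel.

\begin{definition}\label{amen}
A $G$-space $W$ is \emph{amenable} if there are Borel families $\nu_n$ with $\|\nu_n^{\gamma w}-\gamma\nu_n^w\|\to0$ for all composable $\gamma$ and $w$. The foliation is amenable if $M$ is.
\end{definition}

If $Y$ is a Hausdorff piece and $G_Y$ is amenable, then $Y$ is amenable. Every proper $G_Y$-space is amenable, since a cut-off function gives an equivariant family.

\begin{lemma}\label{reiter}
On an amenable space $W$ there is a piecewise affine path of kernels $(m_r)_{r\ge0}$ such that $\|m_r^{q(u)w}-q(u)m_r^w\|\to0$ uniformly on compact subsets of $U\times_{s,p}W$.
\end{lemma}
\begin{proof}
Fix a compact subset $C$, and put $\ell_m(u,w)=\|m^{q(u)w}-q(u)m^w\|$. This function is convex in the kernel $m$, and upper semicontinuous on $C$ by Lemma \ref{usc}. By Ky Fan's minimax theorem,
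$$\inf_m\max_C\ell_m=\sup_{\kappa}\ \inf_m\int\ell_m\,d\kappa,$$
where $\kappa$ runs over the probability measures on $C$. Given $\kappa$, we have $\int\ell_{\nu_n}d\kappa\to0$. Approximate $\nu_n$ by families which equal some $m_i$ on each set of a Borel partition, and then replace this partition by a partition of unity. This approximates $\nu_n$ by kernels, in $L^1$ for the two images of $\kappa$ in $W$. So the right hand side is $0$. Now exhaust by compact sets and interpolate linearly.
\end{proof}

\subsection{The assembly map}

Let $D_x$ be the universal unital graded $C^*$-algebra generated by odd self-adjoint unitaries $c(\nu)$, $\nu\in\Pi_x$, subject to
$$\|c(\nu)-c(\nu')\|^2\le\|\nu-\nu'\|.$$

\begin{lemma}
The $D_x$ are the fibers of a $G$-algebra $D$, with $\gamma c(\nu)=c(\gamma\nu)$. For each kernel $m$ on a space $W$, $w\mapsto c(m^w)$ is a continuous section of $p^*D$.
\end{lemma}
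\begin{proof}
Let $x_l\to x$. In an ultraproduct of the $D_{x_l}$, the elements $(c(m_i^{x_l}))_l$ satisfy the relations of the $c(m_i^x)$, by Lemma \ref{usc}. By density they define a morphism from $D_x$ to this ultraproduct. Hence every polynomial in the $c(m_i^x)$ has upper semicontinuous norm. These polynomials, multiplied by $C_0(M)$, therefore generate a $C_0(M)$-algebra with fibers $D_x$. The last assertion follows by local approximation. Applied to the kernels $q(u)m_i^{s(u)}$ on $U$, it gives the continuity of the action.
\end{proof}

Put $N=\varinjlim D^{\otimes k}$, and let $c_n(\nu)$ be the generators of the $n$-th factor. Let $P=\{\phi\in N[0,1);\ \phi(0)\in C_0(M)\}$, and let $\alpha:P\to C_0(M)$ be evaluation at $0$. Put $\cN=\cS\otimes N$ and $\Lambda=\cS\otimes P$. We have an exact sequence
\begin{equation}\label{cone}
0\to\cN(0,1)\to\Lambda\overset{\alpha}\longrightarrow\cS\to0.
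\end{equation}

\begin{definition}
We put $K_*^{top}(G;A)=K_{*+1}((A\otimes\Lambda)\rtimes G)$. The \emph{assembly map} $\mu$ is the map induced by $\alpha$, followed by $K_{*+1}(\cS\otimes(A\rtimes G))\simeq K_*(A\rtimes G)$.
\end{definition}

This is a homology theory in $A$, and $\mu$ is a natural transformation of theories. This proves Theorem \ref{main}(a).

\begin{prop}\label{basic}
\begin{enumerate}
\item The morphism $\alpha\otimes1:P\otimes P\to P$ is an equivalence.
\item If $B$ is over an amenable space, then $B\otimes\cN$ is null. So $B\otimes\Lambda\to B\otimes\cS$ is an equivalence.
\end{enumerate}
\end{prop}
\begin{proof}
a) An injection $\sigma:\{1,\dots,k\}\to\N$ defines a morphism $D^{\otimes k}\to N$. Suppose $j$ is not a value of $\sigma$. Replacing $c_{\sigma(i)}$ by $\cos\theta\,c_{\sigma(i)}+\sin\theta\,c_j$ preserves the relations, because the square of a sum of anticommuting elements is the sum of their squares. So all these morphisms are homotopic. By continuity, every injection $\N\to\N$ induces the identity of $F(N)$, for every theory $F$.

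It follows that the inclusions $N\to N\otimes D$ and $N\to N\otimes N$ are equivalences. The mapping cone $N\otimes P$ of the latter is thus null, and the kernel of $\alpha\otimes1$ is its suspension.

b) Take $(m_r)$ as in Lemma \ref{reiter}, and view $c(m_r)$ as an odd multiplier of $B\otimes D$. For $\tau\ge0$ define
$$\phi_{r,\tau}:B\otimes\cS\otimes N\to B\otimes\cS\otimes N\otimes D,\qquad b\otimes f\otimes y\mapsto b\,f(\sX+\tau c(m_r))\,y.$$
Since $(\sX+\tau c(m_r))^2=\sX^2+\tau^2$, this tends to $0$ as $\tau\to\infty$. For odd self-adjoint unitaries $c,c'$ of $D$, the resolvent identity gives
$$\|(\sX+\tau c+i)^{-1}-(\sX+\tau c'+i)^{-1}\|\le\frac{\tau}{1+\tau^2}\|c-c'\|.$$
So $(\phi_{r,\cdot})_r$ is an asymptotically equivariant path with values in the cone $(B\otimes\cN\otimes D)[0,\infty)$. At $\tau=0$ it is the inclusion. This inclusion is therefore zero in every theory, and it is an equivalence by the proof of (a).
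\end{proof}

Part (a) has the following consequence, for any $G$-space $Z$ and any $G$-algebra $R$:
\begin{equation}\label{star}
\parbox{12.5cm}{if $C_0(Z)\otimes\Lambda\to C_0(Z)\otimes\cS$ factors through $R$, then $C_0(Z)\otimes\Lambda$ is a retract of $R\otimes\Lambda$.}
\end{equation}
Indeed $\Lambda$ is a retract of $\cS\otimes\Lambda$, and $\alpha\otimes1:\Lambda\otimes\Lambda\to\cS\otimes\Lambda$ is an equivalence.

\section{A Dirac construction}\label{sec:dirac}

\subsection{Hilbert systems}

\begin{definition}
A \emph{Hilbert system} over a $G$-space $Z$ consists of continuous fields $H_n$ ($n\in\N$) of real Hilbert spaces over $Z$ with continuous isometric actions of $G$, and of equivariant maps $v_n:\Pi_{p(z)}\to H_{n,z}$ such that
$$\|v_n(\nu)\|\le1,\qquad\|v_n(\nu)-v_n(\nu')\|^2\le\|\nu-\nu'\|.$$
For every kernel $m$ on $M$, the section $v_n(m)$ must be continuous and nowhere zero, and these sections must be total in each fiber. The system is \emph{unital} if all $v_n(\nu)$ are unit vectors.
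\end{definition}

Put $H=\bigoplus H_n$. It contains a trivial field of infinite rank as a direct summand. By the stabilization theorem we may identify $H$ with $Z\times\cH$, where $\cH=\ell^2_\R$. The action is then a strongly continuous map from $U\times_{s,p}Z$ to the orthogonal group of $\cH$.

Let $\mathbf B=\{(\xi,\rho)\in\cH\times\R_+;\ \|\xi\|\le\rho\}$, with the weak topology on $\cH$. Then $Z\times\mathbf B$ is a $G$-space. It has the invariant open subsets
$$W=\{\xi\ne0\}\ \supset\ W_1=\{2\|\xi\|^2>\rho^2\}.$$

\begin{prop}\label{dirac}
There are an algebra $R$ over $W$ and a zigzag $\delta$ from $R$ to $C_0(Z)\otimes\cS$, made of algebras over $Z$, with the following properties. We write $R_1=R_{W_1}$, and $\delta_1$ for the restriction of $\delta$ to $R_1$.
\begin{enumerate}
\item If the system is unital, then $C_0(Z)\otimes\Lambda\to C_0(Z)\otimes\cS$ factors through $\delta$.
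\item Let $Z'\to Z$ be a map of $G$-spaces. Let $(\eta_r)_{r\ge0}$ be a uniformly norm continuous path of continuous unit sections of $H$ over $Z'$, asymptotically invariant uniformly on compact subsets of $U\times_{s,p}Z'$. Then for every $B$ over $Z'$, the zigzag $1\otimes\delta_1:B\otimes_ZR_1\to B\otimes\cS$ has a right inverse.
\item For each compact subgroup $K\subset G_x^x$, the fiber $R_x$ is an inductive limit of $K$-invariant graded subhomogeneous subalgebras.
\end{enumerate}
\end{prop}

\subsection{Proof of Proposition \ref{dirac}}

\paragraph{The weight.} The operators $g$ of the action lie in an increasing union of strongly compact sets $C_l$. Let $p_j$ be the projection on the first $j$ basis vectors of $\cH$. Quasi-central approximate units in $C(C_l)\otimes\cK$ \cite{Arv} provide convex combinations $e_l$ of the $p_j$, $j\ge l$, with $\|[g,e_l]\|\le2^{-l}$ on $C_l$. Put $h=\sum_l(1-e_l)$. It is a positive diagonal operator with compact resolvent, and $\|ghg^{-1}-h\|$ is bounded on each $C_l$.

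\paragraph{The Fock space.} Let $\cE=\mathrm{Sym}(\cH_\C)\otimes\bigwedge(\cH_\C)$, graded by the parity of the second factor. Let $a(v)$ and $b(v)$ be the bosonic and fermionic annihilation operators, and $a_j,b_j$ those of the basis vectors. The operators $c(v)=b(v)+b(v)^*$ generate the Clifford algebra $\Cl$ of $\cH$. For a real symmetric operator $T$ on $\cH$ put
$$\partial_T=\sum_{i,j}T_{ij}(a_i^*b_j+b_i^*a_j).$$
This operator is linear in $T$, is covariant under the orthogonal group, and preserves the number of particles. Its square is the second quantization of $T^2$. Hence $T^2\le T'^2$ implies $\|\partial_T\zeta\|\le\|\partial_{T'}\zeta\|$.

For $\lambda>0$ and $0<\hbar\le1$ take $T=\lambda(1+\hbar h)$ and $\beta=\sX+\partial_T$. The operator $\partial_T$ has compact resolvent and its kernel is the vacuum line. So $f\mapsto f(\beta)$ is a graded morphism $\cS\to\cS\otimes\cK(\cE)$, which depends continuously on $(\lambda,\hbar)$. As $\lambda\to\infty$ it converges, uniformly in $\hbar$, to the corner embedding given by the vacuum. We have $gTg^{-1}-T=\lambda\hbar(ghg^{-1}-h)$ and $T\ge\lambda$. The resolvent identity therefore gives
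\begin{equation}\label{equiv}
\|g(\beta+i)^{-1}g^{-1}-(\beta+i)^{-1}\|\le\hbar\,\|ghg^{-1}-h\|\qquad\text{for all }\lambda>0.
\end{equation}

\paragraph{The algebra.} Take $\lambda=\hbar$, and put $\cJ=(\cS\otimes\cK(\cE))(0,1]$. Let $\cQ$ be the algebra of bounded functions of $\hbar$ generated by $\cJ$ and $\Cl\cdot f(\beta)\cdot\Cl$, $f\in\cS$. Put $\cA=\cQ/\cJ$. By \eqref{equiv}, $C_0(Z,\cQ)$ and $C_0(Z,\cA)$ are $G$-algebras, and $f\mapsto f(\beta)$ defines an equivariant morphism $\bar\beta:C_0(Z)\otimes\cS\to C_0(Z,\cA)$.

Put $\beta_v=\beta-c(v)$. By the resolvent series, $\cA$ is also generated by $\Cl\cdot f(\beta_v)\cdot\Cl$, for any fixed $v$. For finitely supported $v,v'\in\cH$, the commutation relations give
$$\beta_v^2=\sX^2+\partial_T^2-a(Tv)-a(Tv)^*+\|v\|^2,\qquad[\beta_v^2,c(v')]=b(T^2v')^*-b(T^2v').$$
These identities hold on the algebraic Fock space, which is a core for $\beta_v$, and $c(v')$ is bounded for the graph norm of $\beta_v$. Hence $\|[(1+\beta_v^2)^{-1},c(v')]\|\le\|T^2v'\|$, which tends to $0$ with $\hbar$. By continuity in $v$ and $v'$, every $(1+\beta_v^2)^{-1}$ is central in $\cA$.

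In an irreducible representation of $\cA$, the element $(1+\beta_v^2)^{-1}$ is a scalar, and it is nonzero since it generates $\cA$ as an ideal. So each $\beta_v=\beta-c(v)$ becomes a bounded operator with scalar square. There is thus a point $(\xi,\rho)\in\mathbf B$ such that, in this representation,
\begin{equation}\label{cliff}
\beta^2=\rho^2,\qquad\beta c(v)+c(v)\beta=2\langle\xi,v\rangle,\qquad\beta_v^2=\|\xi-v\|^2+\rho^2-\|\xi\|^2.
\end{equation}
The last formula shows that $(\xi,\rho)$ depends continuously on the primitive ideal. By the Dauns-Hofmann theorem, $C_0(Z,\cA)$ is an algebra over $Z\times\mathbf B$. We let $R$ be its ideal over $W$.

By \eqref{cliff}, in each irreducible representation, $\beta$ and $k$ operators $c(v)$ generate an algebra of dimension at most $2^{k+1}$. So $\cA$ is an inductive limit of subhomogeneous algebras; in particular it is nuclear. Use the operators $c(\eta)$, with $\eta$ in a finite dimensional $K$-invariant subspace of $C_0(Z_x,\cH)$, together with $C_0(Z_x)$ and the $f(\beta)$. By the Peter-Weyl theorem this exhausts $C_0(Z_x,\cA)$. Intersecting with the ideal $R_x$ proves (c).

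\paragraph{The zigzag.} The quotient map $C_0(Z,\cQ)\to C_0(Z,\cA)$ has contractible kernel. Invert it, evaluate at $\hbar=1$, and invert the vacuum corner embedding. This gives a zigzag $\bar\delta$ from $C_0(Z,\cA)$ to $C_0(Z)\otimes\cS$; let $\delta$ be its restriction to $R$.

Now take $\lambda=\hbar/\theta$ with $\theta\in[0,1]$. By \eqref{equiv}, the morphisms $f\mapsto f(\beta)$ form an asymptotically equivariant path as $\hbar\to0$, with values in $(C_0(Z)\otimes\cS\otimes\cK(\cE))[0,1]$. Comparing $\theta=1$ with $\theta=0$ gives $\bar\delta\bar\beta=1$.

\paragraph{Proof of (a).} The formula $c_n(\nu)\mapsto c(v_n(\nu))$ defines an equivariant morphism $C_0(Z)\otimes N\to C_0(Z,\Cl)$. Over $\{\xi=0\}$, the $c(v)$ anticommute with $\beta$, by \eqref{cliff}. So the composite of $\bar\beta$ with the quotient map $C_0(Z,\cA)\to C_0(Z,\cA)/R$ extends to $C_0(Z)\otimes\cN$. We obtain a morphism from $C_0(Z)\otimes\Lambda$ to the mapping cone of this quotient map, and that cone is equivalent to $R$. Thus $\bar\beta\alpha$ factors through $R$, and $\alpha=\bar\delta\bar\beta\alpha$ factors through $\delta$.

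\paragraph{Proof of (b).} The inclusion of $\cS'=C_0(-\frac12,\frac12)$ in $\cS$ is a graded homotopy equivalence. The maps $b\otimes f\mapsto b\,f(\beta-\tau c(\eta_r))$, $\tau\in[0,1]$, form an asymptotically equivariant path from $B\otimes\cS'$ to $(B\otimes_ZC_0(Z,\cA))[0,1]$. At $\tau=0$ it is $1\otimes\bar\beta$.

If $\|v\|=1$ and $\beta_v^2<\frac14$ in \eqref{cliff}, then $\|\xi\|>\frac12$ and $\rho^2-\|\xi\|^2<\frac14<\|\xi\|^2$. So at $\tau=1$ the path takes values in $B\otimes_ZR_1$. Since $\bar\delta\bar\beta=1$, it is the required right inverse. \qed

\subsection{The case of a Hausdorff piece}

Let $Y$ be a Hausdorff piece. Take $Z=Y$, $H_{n,y}=L^2_\R(G^y)$ and $v_n(\nu)=\sqrt\nu$. This is a unital Hilbert system. We write $W^Y$, $W_1^Y$, $R^Y$, $R_1^Y$ for the associated objects, and $\Lambda_Y=C_0(Y)\otimes\Lambda$.

\begin{prop}\label{proper}
The $G_Y$-space $W_1^Y$ is proper. There is a zigzag $\theta$ from $\Lambda_Y$ to $R_1^Y$ with $\delta_1\theta=\alpha$. Moreover $\Lambda_Y$ is a retract of $R_1^Y\otimes\cS$.
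\end{prop}
\begin{proof}
We drop the superscripts. For a compact subset of $W_1$ there is a compact set $C\subset G_Y$ such that $\int_C|\xi|^2>\rho^2/2$ at all its points; this follows from lower semicontinuity. If $\gamma$ sends one of these points to another, then $\gamma C$ meets $C$. So $W_1$ is proper (compare \cite{KS}).

The family $|\xi|^2/\|\xi\|^2$ on $W$ is Borel and equivariant, so $W$ is amenable. Lemma \ref{reiter} gives sections $\eta_r=v_1(m_r)$ over $W$. Proposition \ref{dirac} now provides zigzags $\theta':\Lambda_Y\to R$ and $\theta'':R\otimes\cS\to R\otimes R_1$ with $\delta\theta'=\alpha$ and $(1\otimes\delta_1)\theta''=1$. Let $\Delta:\Lambda_Y\to\Lambda_Y\otimes\cS$ be induced by the comultiplication of $\cS$, and put
$$\theta=(\ev_0\delta\otimes1)\,\theta''\,(\theta'\otimes1)\,\Delta.$$
Then $\delta_1\theta=(\ev_0\alpha\otimes1)\Delta=\alpha$. By \eqref{star}, $\Lambda_Y$ is a retract of $R_1\otimes\Lambda$. This algebra is equivalent to $R_1\otimes\cS$ by Proposition \ref{basic}(b).
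\end{proof}

\section{Reduction to the leaves}\label{sec:leaves}

Outside Hausdorff pieces, the spaces $L^2(G^x)$ do not form a continuous field. We shall start from a Borel field and make it continuous on a larger space, at no cost in any theory.

\subsection{From Borel fields to continuous fields}

Let $Y\subset M$ be locally closed and saturated. A \emph{Gram sequence at $x$} is a sequence $k=(k_n)$ of real positive definite functions on $\Pi_x\times\Pi_x$ such that
$$k_n(\nu,\nu)\le1,\qquad k_n(\nu,\nu)+k_n(\nu',\nu')-2k_n(\nu,\nu')\le\|\nu-\nu'\|.$$

\begin{prop}\label{convex}
Let $(k^x)_{x\in Y}$ be an invariant family of Gram sequences. Assume that for all kernels $m,m'$ on $M$, the functions $k_n^x(m^x,m'^x)$ are Borel and the functions $k_n^x(m^x,m^x)$ are locally bounded away from $0$. Then there is a Hilbert system over a $G$-space $Z$, with proper anchor $Z\to Y$, such that:
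\begin{enumerate}
\item If $p:O\to Y$ is an open map, $m,m'$ are kernels on $O$, and $k_n^{p(w)}(m^w,m'^w)$ lies in a closed interval for all $w\in O$, then $\langle v_n(m^w),v_n(m'^w)\rangle$ lies in this interval at all points of $Z_{p(w)}$.
\item The algebra $C_0(Y)$ is a retract of $C_0(Z)$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\widehat Z$ be the set of pairs $(x,k)$, with $x\in Y$ and $k$ a Gram sequence at $x$. The coordinates $k_n(m_i^x,m_j^x)$ embed it in $Y\times I$, where $I=[-1,1]^{\N^3}$. By Lemma \ref{usc} the image is closed, and $(w,k)\mapsto k_n(m^w,m'^w)$ is continuous for all kernels $m,m'$ on any space over $Y$. So $\widehat Z$ is a $G$-space, and $G$ acts by affine maps between its compact convex fibers.

Let $Z^0$ be the closure of the graph of $x\mapsto k^x$. It is invariant because $s$ is open. Let $Z$ be the set of barycenters of probability measures on the fibers of $Z^0$. It is closed and invariant, with convex fibers. The estimate in (a) passes to $Z^0$ because $p$ is open, and then to $Z$ by convexity. The Hilbert spaces defined by the Gram sequences $z\in Z$ form the Hilbert system; the $v_n(m)$ are nowhere zero by (a).

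We prove (b). Let $\mathcal C$ be the convex set of maps $\sigma(x)=\sum_j\phi_j(x)\delta_{z_j}$, where $(\phi_j)$ is a finite partition of unity on $Y$ and the $\delta_{z_j}$ are point masses on $Z$. For $f\in C_0(Z)$ choose a bounded continuous map $\tilde f:U_Y\to C_0(Z)$ with $\tilde f(u)(z)=f(q(u)z)$ when $p(z)=s(u)$. For $\sigma\in\mathcal C$ and $f'\in C_0(Y)$ consider the continuous functions
$$u\mapsto\sigma(t(u))(f)-\sigma(s(u))(\tilde f(u)),\qquad x\mapsto\sigma(x)(f'\circ p)-f'(x).$$
They are affine in $\sigma$ and uniformly bounded. They vanish if $\sigma$ is replaced by the Borel map $x\mapsto\delta_{(x,k^x)}$. For any finite measure on $Y$, this Borel map is almost everywhere the weak limit of a sequence in $\mathcal C$.

By dominated convergence and the Hahn-Banach theorem, any finite number of these functions can therefore be made uniformly small on given compact sets by one choice of $\sigma$. Use dense sequences of $f$ and $f'$, and interpolate linearly. We get a path $(\sigma_r)_{r\ge0}$ in $\mathcal C$ along which the functions tend to $0$ uniformly on compact sets.

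Suppose that $u_l\to u$ in $U_Y$ and $r_l\to\infty$, and that $\sigma_{r_l}(s(u_l))$ and $\sigma_{r_l}(t(u_l))$ converge vaguely to $\kappa$ and $\kappa'$. Then $\kappa$ is a probability measure on $Z_{s(u)}$ and $\kappa'=q(u)_*\kappa$. Let $z_r(x)\in I$ be the barycenter of the $I$-component of $\sigma_r(x)$, and put
$$Z'=\{(x,z_r(x),r);\ x\in Y,\ r\ge0\}\cup(Z\times\{\infty\})\subset Y\times I\times[0,\infty].$$
No mass escapes in the above limits, so barycenters converge to barycenters. Since the fibers of $Z$ are convex, $Z'$ is closed. Let $G$ act on $Z'\setminus Z\simeq Y\times[0,\infty)$ through $Y$. Since the action on $Z$ is affine, the resulting action on $Z'$ is continuous.

The restriction $C_0(Z')\to C_0(Z)$ has contractible kernel, so it is an equivalence. Evaluation at $r=0$ is a left inverse of $C_0(Y)\to C_0(Z')$.
\end{proof}

\subsection{Mixing along the leaves}

Call a subset of $M\times M$ \emph{bounded} if it is contained in $(t,s)(C)$ for a compact $C\subset U$. Inverses and compositions of bounded relations are bounded.

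\begin{definition}
A Hilbert system over $Z$ is \emph{mixing} if, for every section $\eta=v_n(m)$, every compact $Z_0\subset Z$ and every $\varepsilon>0$, the set
$$\{(t(\gamma),s(\gamma));\ \exists z\in Z_0,\ \gamma z\in Z_0,\ \langle\eta(\gamma z),\gamma\eta(z)\rangle>\varepsilon\}$$
is bounded.
\end{definition}

The system of Proposition \ref{convex} is mixing as soon as the sets
\begin{equation}\label{mix}
\big\{(t(\gamma),s(\gamma))\in Y_0\times Y_0;\ k_n^{t(\gamma)}(m^{t(\gamma)},\gamma m^{s(\gamma)})>\varepsilon\big\},\qquad Y_0\subset Y\text{ compact},
\end{equation}
are bounded. Indeed, if such a set lies in $(t,s)(C)$, apply Proposition \ref{convex}(a) to the open set of $u\in U_Y$ such that $t(u),s(u)$ are interior to $Y_0$ and $(t,s)(u)\notin(t,s)(C)$.

\begin{prop}\label{peaks}
Consider a mixing system, an algebra $B$ over the associated space $W$, and a theory $F$. Assume that $F(B_E)=0$ for every invariant locally closed $E\subset W$ whose anchor is a continuous map into a leaf with its manifold topology. Then $W$ is negligible.
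\end{prop}
\begin{proof}
Let $W'\subset W$ be closed, invariant and nonempty. By Lemma \ref{negl}, it is enough to find a nonempty invariant open subset of $W'$ with a continuous invariant map to a manifold, whose fibers are sets $E$ as in the statement.

Let $d$ be the largest dimension of a leaf met by $p(W')$, and let $w_0=(z_0,\xi_0,\rho_0)\in W'$ lie over such a leaf. By \cite[Prop.~1.12]{AS1} there are a neighborhood $M_0$ of $p(w_0)$ and a submersion $\tau:M_0\to\Sigma$, with connected $d$-dimensional fibers, each contained in a leaf. So $\tau$ is locally constant on each $d$-dimensional leaf, and its fibers there are open.

As $\xi_0\ne0$, there are a section $\eta=\pm v_n(m)$ and $a>0$ with $\langle\xi_0,\eta(z_0)\rangle>a$. Choose a relatively compact open neighborhood $O$ of $w_0$ in $W'$, with $Y_0:=p(\overline O)\subset M_0$, on which $\langle\xi,\eta(z)\rangle>a$. Let $\rho_1$ be a bound for $\rho$ on $O$. All points of $Y_0$ lie on $d$-dimensional leaves. For $w\in W'$ put
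$$S(w)=\{\tau(p(w'));\ w'\in O\cap Gw\}\subset\Sigma.$$

\emph{The cardinality of $S(w)$ is bounded.} Put $\varepsilon=a^2/2\rho_1^2$. Let $(t,s)(C)$ contain the set given by the mixing condition for $\eta$, $\varepsilon$ and the projection of $\overline O$ to $Z$. Cover $C\cap t^{-1}(Y_0)$ by finitely many, say $b$, open subsets of $t^{-1}(M_0)$ with connected $s$-fibers. Then, for $y\in Y_0$, the map $\tau$ takes at most $b$ values on $Y_0\cap t(C\cap U_y)$.

If $S(w)$ has more than $(l-1)b$ elements, we can thus choose successively $w_1,\dots,w_l\in O\cap Gw$ such that $(p(w_i),p(w_j))\notin(t,s)(C)$ for $j<i$. Write $w=(z,\xi,\rho)=\gamma_iw_i$, and put $\eta_i=\gamma_i\eta(z_i)\in H_z$. We have $\|\eta_i\|\le1$ and $\langle\xi,\eta_i\rangle>a$, and $\langle\eta_i,\eta_j\rangle\le\varepsilon$ for $i\ne j$. Hence
$$l^2a^2<\Big\langle\xi,\sum_i\eta_i\Big\rangle^2\le\rho_1^2(l+l^2\varepsilon),\qquad\text{that is,}\qquad l<2\rho_1^2/a^2.$$

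\emph{The invariant map.} For $\Sigma'\subset\Sigma$ open, the set of $w$ such that $S(w)$ meets $\Sigma'$ is the saturation of an open set, so it is open. Let $k\ge1$ be the maximal cardinality of $S(w)$. It follows that $\{|S|=k\}$ is open in $W'$, and that on this set $S$ is a continuous invariant map to the manifold of $k$-element subsets of $\Sigma$.

Let $E$ be a nonempty fiber of this map. It lies over a single leaf $L$. On $E\cap O$ the anchor takes values in finitely many fibers of $\tau$, on which the topologies of $L$ and $M$ agree. So it is continuous into $L$ there. Every point of $E$ has a neighborhood in $E$ which is carried into $E\cap O$ by a bisection. So the anchor is continuous into $L$ on all of $E$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\subsection{Going down to compact subgroups}

\begin{thm}\label{local}
Let $F$ be a theory such that $F(\Ind_K^GB)=0$ for all $x\in M$, all compact subgroups $K\subset G_x^x$, and all graded $K$-algebras $B$ of type I. Then $F(\Lambda)=0$.
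\end{thm}
\begin{proof}
Take $Y=M$ and, for all $n$,
$$k_n^x(\nu,\nu')=\int_M\sqrt{s_*\nu\ s_*\nu'}.$$
This is an invariant family of Gram sequences with $k_n^x(\nu,\nu)=1$. For kernels $m,m'$, the function $k_n^x(m^x,m'^x)$ is the infimum of the continuous functions
$$\frac12\int f\,ds_*m^x+\frac12\int f^{-1}\,ds_*m'^x$$
over all positive continuous $f$ on $M$. So it is Borel.

We have $s_*(\gamma\nu)=s_*\nu$. So if $C$ is the support of the density of $m$ over $Y_0$, the set \eqref{mix} lies in $(t,s)(C\circ C^{-1})$. Proposition \ref{convex} thus gives a unital mixing system. By Propositions \ref{convex}(b) and \ref{dirac}(a), and by \eqref{star}, $\Lambda$ is a retract of $R\otimes\Lambda$.

By Proposition \ref{peaks} it remains to show that $F(R_E\otimes\Lambda)=0$ when the anchor of $E$ is continuous into a leaf $L$. This algebra equals $R_E\otimes\Lambda_L$. By Proposition \ref{proper} it is a retract of $B=R_E\otimes R_1^L\otimes\cS$, an algebra over the proper $G_L$-space $W_1^L$.

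Fix $x\in L$. By the slice theorem \cite{Pal} for the Lie group $G_x^x$, the space $W_1^L$ is covered by invariant open sets which map equivariantly to some $G_x/K$, with $K$ compact. Over an invariant locally closed subset of such a set, $B$ has the form $\Ind_K^GB'$. Here $B'$ is a $K$-equivariant graded subquotient of $R_x\otimes R_{1,x}^L\otimes\cS$. By Proposition \ref{dirac}(c), $B'$ is an inductive limit of graded $K$-algebras of type I. So $F(\Ind_K^GB')=0$, and $F(B)=0$ by Lemma \ref{negl}(a).
\end{proof}

\begin{cor}\label{down}
The functor $K_*^{top}(G;\cdot)$ inverts weak equivalences. For every $A$, the morphism $1\otimes\alpha:A\otimes\Lambda^\flat\to A\otimes\cS^\flat$ is a weak equivalence, and $\mu$ is bijective for $A\otimes\Lambda^\flat$.
\end{cor}
\begin{proof}
Passing to mapping cones, assume that $K_*(A_x\rtimes K)=0$ for all $x$ and $K$. We must show that $K_*^{top}(G;A)=0$. By Theorem \ref{local} and \eqref{green}, it suffices to show that $K_*((A_x\otimes B)\rtimes K)=0$ for every $K$-algebra $B$ of type I.

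By \cite[Thm.~3.10]{DEM}, such a $B$ lies in the localizing subcategory of $KK_K$ generated by the algebras $\Ind_{K'}^KM_l(\C)$, where $K'\subset K$ is closed and acts on $M_l(\C)$ by automorphisms. So we may assume $K=K'$ and $B=M_l(\C)$. The Dolbeault operator makes $\C$ a $KK_K$-retract of $C(\C P^{l-1})$. The tautological projection shows that $C(\C P^{l-1})\otimes M_l(\C)$ is equivariantly Morita equivalent to $C(\C P^{l-1})$. Finally, $\C P^{l-1}$ is built from finitely many cells $K/K''\times\R^j$, for which the vanishing holds by assumption. This proves the first assertion.

Each $G_x/K$ is amenable. So \eqref{green} and Proposition \ref{basic}(b) give $K_*((A_x\otimes\cN_x)\rtimes K)=0$. By \eqref{cone}, $1\otimes\alpha$ is a weak equivalence. Hence the map induced by $\alpha$ on the middle factor of $(A\otimes\Lambda^\flat\otimes\Lambda^\flat)\rtimes G$ is an isomorphism in $K$-theory. Exchanging the last two factors gives the last assertion.
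\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(c)]
Let $K'$ be a theory on trivially graded $G$-algebras which inverts weak equivalences, and let $\mu':K'\to K_*(\cdot\rtimes G)$ be a natural transformation of theories. On the algebras $A\otimes\Lambda^\flat$, a factorization has to be $\mu^{-1}\mu'$. Both $K'$ and $K^{top}$ invert the morphism from $A\otimes\Lambda^\flat$ to the suspension of $A$. So this formula determines a unique natural factorization for all $A$.
\end{proof}

\subsection{Comparison with the classical map}

Let $Y$ be a Hausdorff piece and $\cG=G_Y$. In this subsection we forget all gradings, and we write $W_1,R_1$ for $W_1^Y,R_1^Y$. Let
$$K_*^{cl}(A)=\varinjlim_XKK^*_\cG(C_0(X),A)$$
be the classical left hand side, with $X$ running over the cocompact proper $\cG$-spaces. Let $\mu^{cl}$ be the classical full assembly map. We use two standard facts \cite{LeGall,Tu1,Tu2}. The assembly map of a proper groupoid is bijective for all coefficients. A surjection with an equivariant completely positive contractive section and a contractible kernel is invertible in $KK_\cG$.

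\begin{lemma}\label{kk}
There is a class $\mathsf d\in KK_\cG(R_1,C_0(Y\times\R))$ which induces the same map as $\delta_1$ on $K_*((A\otimes\cdot)\rtimes\cG)$, for every $\cG$-algebra $A$.
\end{lemma}
\begin{proof}
We adapt an argument of Kasparov and Skandalis \cite{KS}. Let $\pi:Q\to R_1$ be the restriction of the quotient map $C_0(Y,\cQ)\to C_0(Y,\cA)$ to the preimage of $R_1$. Its kernel $J$ is contractible. It suffices to find a right inverse of $\pi$ in $KK_\cG$. Since $\cA$ is nuclear, $\pi$ has a $C_0(Y)$-linear completely positive contractive section $\sigma$.

Let $\cK$ be the field of compact operators on the $L^2(\cG^y)$. Let $\kappa$ be a cut-off function on $W_1$. Let $\chi:W_1\to[0,1]$ be continuous, equal to $1$ on the support of $\kappa$, with support proper over $W_1/\cG$. The formula $(Ia)(\gamma)=(\gamma\kappa)^{1/2}a$ defines an equivariant isometry $I:R_1\to L^2(\cG,R_1)$. It gives a morphism $\iota(a)=IaI^*$ from $R_1$ to $R_1\otimes\cK$, which is the identity up to Morita equivalence.

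The algebra $Q\rtimes\cG$ acts on $L^2(\cG,Q)$ by invariant operators, and likewise for $R_1$ and $J$. The projection $e=II^*$ comes from a multiplier of $R_1\rtimes\cG$. For $a\in R_1$, let $\Theta(a)$ be the operator of multiplication by $\gamma\mapsto\gamma\sigma(\chi\cdot\gamma^{-1}a)$ on $L^2(\cG,Q)$. The map $\Theta$ is equivariant, completely positive and contractive. By properness this function vanishes at infinity, so $\Theta(a)(Q\rtimes\cG)\subset Q\otimes\cK$. Moreover $\pi(\Theta(a))e=\iota(a)$.

Let $(u_l)$ be an approximate unit of $R_1\rtimes\cG$, and lift $eu_l$ to contractions $y_l\in Q\rtimes\cG$. The equivariant maps $a\mapsto y_l^*\Theta(a)y_l$ lift the maps $u_l\iota(\cdot)u_l$, which converge pointwise to $\iota$. Arveson's proof that liftable maps form a closed set \cite{Arv} only uses a quasi-central approximate unit for $J\otimes\cK$. We may take it in $J\rtimes\cG$, so that it is invariant. Hence $\iota$ has an equivariant completely positive contractive lift to $Q\otimes\cK$.

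The pull-back $Q'\to R_1$ of $\pi\otimes1$ along $\iota$ is therefore invertible in $KK_\cG$. Its inverse, followed by $Q'\to Q\otimes\cK$ and the Morita equivalence, is a right inverse of $\pi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(b)]
By tensoring with $\Lambda_Y$ and applying descent, $K^{top}$ is a functor on $KK_\cG$, and $\mu$ is natural. Let $[X]\in K_0^{cl}(C_0(X))$ be the class of the identity. Every element of $K^{cl}_*(A)$ is of the form $y_*[X]$, with $y\in KK^*_\cG(C_0(X),A)$. By Proposition \ref{basic}(b), $\mu$ is bijective for $C_0(X)$. We put
$$c(y_*[X])=y_*\,\mu^{-1}\mu^{cl}[X].$$
This is compatible with maps between the spaces $X$. It defines a transformation $c:K^{cl}\to K^{top}$, natural on $KK_\cG$, with $\mu c=\mu^{cl}$.

Let $B$ be over a proper space $X'$. Invert the assembly map of $X'\rtimes\cG$ and forget the $C_0(X')$-structure. This gives a right inverse $j_{X'}:K_*(B\rtimes\cG)\to K_*^{cl}(B)$ of $\mu^{cl}$, natural on $KK_{X'\rtimes\cG}$. If the structure of $B$ comes from a space $X''\to X'$, then $j_{X''}=j_{X'}$. Using Proposition \ref{proper} and Lemma \ref{kk}, let $c'$ be the composite
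$$K_{*+1}((A\otimes\Lambda)\rtimes\cG)\overset\theta\longrightarrow K_{*+1}((A\otimes R_1)\rtimes\cG)\overset{j_{W_1}}\longrightarrow K^{cl}_{*+1}(A\otimes R_1)\overset{\mathsf d}\longrightarrow K^{cl}_*(A).$$
It is natural on $KK_\cG$, and $\mu^{cl}c'=\mu$.

For $A=C_0(X)$ we have $j_{W_1}=j_{X\times_YW_1}=j_X$ on $A\otimes R_1$, and $1\otimes\mathsf d$ is $C_0(X)$-linear. So $c'c[X]$ lies in the image of $j_X$. So does $[X]$, and the two classes have the same image under $\mu^{cl}$. Hence $c'c[X]=[X]$, and $c'c=1$ by naturality.

Finally $\mu cc'=\mu$. By Corollary \ref{down}, this gives $cc'=1$ on $A\otimes\Lambda^\flat$, hence on the suspension of $A$, hence on $A$.
\end{proof}

\begin{remark}\label{telescope}
Suppose that $M$ is filtered as in Theorem \ref{main}(d), with strata which are Hausdorff pieces. Let $K'$ be a theory and $\mu':K'\to K_*(\cdot\rtimes G)$ a natural transformation of theories, which restricts to the classical assembly map on algebras over each stratum. Then $(K',\mu')$ is isomorphic to $(K^{top},\mu)$. Indeed, by (b), Corollary \ref{down}, the five lemma and continuity, $K'$ inverts weak equivalences and $\mu'$ is bijective for all $A\otimes\Lambda^\flat$. This is the behavior one expects from the version with coefficients of the telescopic construction, which is announced in \cite{AS}.
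\end{remark}

\subsection{The Haagerup condition}

A function $\psi:G_Y\to\R_+$ is \emph{of negative type} if it vanishes on units and $\psi(\gamma^{-1}\gamma')$ is symmetric and conditionally negative definite on each $G^x$.

\begin{definition}\label{haag}
A locally closed saturated set $Y$ satisfies the \emph{Haagerup condition} if the groups $G_x^x$, $x\in Y$, are a-T-menable, and there is a function $\psi$ of negative type on $G_Y$ such that:
\begin{itemize}
\item $\psi\circ q$ is Borel and locally bounded on $U_Y$;
\item for $Y_0\subset Y$ compact and $r>0$, the set $\{(t(\gamma),s(\gamma))\in Y_0\times Y_0;\ \psi(\gamma)\le r\}$ is bounded.
\end{itemize}
\end{definition}

A Hausdorff piece whose groupoid is a-T-menable in the sense of \cite{Tu2} satisfies this condition. Note that we do not ask $\psi$ to be proper on the isotropy groups.

\begin{thm}\label{hk}
If $Y$ satisfies the Haagerup condition, then $\Phi((A_Y\otimes\cN)\rtimes G)=0$ for every $A$ and every theory $\Phi$ on $C^*$-algebras.
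\end{thm}
\begin{proof}
Put
$$k_n^x(\nu,\nu')=\iint e^{-\psi(\gamma_1^{-1}\gamma_2)/n}\,d\nu(\gamma_1)\,d\nu'(\gamma_2).$$
The integrand is positive definite by Schoenberg's theorem, and takes values in $[0,1]$. So $k_n^x$ is positive definite, and its value on $\nu-\nu'$ is at most $\frac12\|\nu-\nu'\|^2\le\|\nu-\nu'\|$. We get an invariant Borel family of Gram sequences.

Since $\psi$ is locally bounded, on each compact set the quantities $k_n^x(m^x,m^x)$ and $k_n^{t(u)}(m^{t(u)},q(u)m^{s(u)})$ are at least $e^{-r/n}$, for some $r$ independent of $n$. So Proposition \ref{convex} applies. By its part (a), for a fixed kernel $m$, the unit sections $v_n(m)/\|v_n(m)\|$ are asymptotically invariant, uniformly on compact sets. They are mutually orthogonal, and we join them by rotations. By Propositions \ref{convex}(b) and \ref{dirac}(b), $C_0(Y)\otimes\cS$ is a retract of $R_1$.

The system is mixing. Indeed, suppose $k_n^{t(\gamma)}(m^{t(\gamma)},\gamma m^{s(\gamma)})>\varepsilon$ with $t(\gamma),s(\gamma)\in Y_0$. Then $\psi(\gamma_1^{-1}\gamma\gamma_2)\le n\log(1/\varepsilon)$ for some $\gamma_1,\gamma_2$ in the image of a fixed compact subset of $U_Y$. So the set \eqref{mix} is contained in a composition of three bounded relations.

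Consider the theory $F(B)=\Phi((A\otimes B^\flat\otimes\cN)\rtimes G)$. We have to show that $F(C_0(Y)\otimes\cS)=0$. By Proposition \ref{peaks} it suffices to show that $F(B)=0$ for every algebra $B$ over a leaf $L\subset Y$.

Let $x\in L$ and $\Gamma=G_x^x$. By the Higson-Kasparov theorem \cite{HK}, $\C$ is $KK_\Gamma$-equivalent, up to suspension, to a proper trivially graded $\Gamma$-algebra $A_0$. By \eqref{green}, $(A\otimes B^\flat\otimes\cN)\rtimes G$ is then $KK$-equivalent, up to suspension, to
$$\big(\Ind_\Gamma^G(A_x\otimes B_x^\flat\otimes A_0)\otimes\cN\big)\rtimes G.$$
The induced algebra is over a proper $G_L$-space, so $\Phi$ vanishes on this crossed product by Proposition \ref{basic}(b). As $\Phi$ is stable, split exact and homotopy invariant, it factors through $KK$. So $F(B)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(d)]
Let $\Phi$ be a theory on $C^*$-algebras. By Proposition \ref{basic}(b) and Theorem \ref{hk}, $\Phi((A_Y\otimes\cN)\rtimes G)=0$ for each stratum $Y$. By exactness and continuity, $\Phi((A\otimes\cN)\rtimes G)=0$. By \eqref{cone}, $\Phi$ inverts $(1\otimes\alpha)\rtimes G$. Taking $\Phi=K_*$ shows that $\mu$ is an isomorphism.

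For the remaining assertions we use the theorem of Bunke and D\"unzinger \cite{BD}: the stable $\infty$-category $\mathrm E$ of $E$-theory is presentable and dualizable, and the functor from $C^*$-algebras to $\mathrm E$ preserves inductive limits. A dualizable category is a retract of a compactly generated one. So colimit preserving functors from $\mathrm E$ to spectra detect zero objects. Their homotopy groups are theories in our sense, hence $(1\otimes\alpha)\rtimes G$ is an $E$-equivalence.

Finally, the bootstrap class is generated by the compact object $\C$. The localization $\mathrm E\to\mathrm E$ which kills it therefore preserves colimits. Compose it with any colimit preserving functor to spectra. This gives a theory $\Phi$ which vanishes on algebras of type I. If $B$ is of type I and $K$ is compact, then $B\rtimes K$ is of type I. So \eqref{green} and Theorem \ref{local} give $\Phi(\Lambda\rtimes G)=0$. Thus, for every singular foliation, $\Lambda\rtimes G$ lies in the bootstrap class of $E$-theory. Under the hypothesis of (d), so does $C^*(M,\cF)$.
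\end{proof}

\section{Back to the examples}\label{sec:ex}

\paragraph{Actions of amenable groups.} Let $\cF$ be given by an action of an amenable connected Lie group $\Gamma$. The groupoid $M\rtimes\Gamma$ is a chart which maps onto $G$. The images of a Reiter sequence of $\Gamma$ satisfy Definition \ref{amen}. So Theorem \ref{main}(d) applies with a single stratum, whatever the singularities of the action. This includes all flows.

\paragraph{A minimal non-Hausdorff foliation.} By Ghys and Sergiescu \cite{GS}, the standard action of Thompson's circle group is topologically conjugate to a smooth action. Suspend it along a surjection from a surface group. We get a minimal foliation of a closed $3$-manifold, whose holonomy groupoid is equivalent to the groupoid of germs of the action.

This groupoid is not Hausdorff, because a germ at a dyadic point can be trivial on one side only. On the dyadic orbit it is transitive, with isotropy $\Z^2$. Elsewhere it is a restriction of the groupoid of the doubling map, which is amenable. So the foliation is amenable in the Borel sense, and Theorem \ref{main}(d) applies. Neither \cite{AS} nor \cite{Tu2} covers this example.

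\paragraph{Linear actions.} For $SL(n,\R)$ acting on $\R^n$, the groupoid $G$ is the union of the pair groupoid of $\R^n\setminus\{0\}$ and of the group $SL(n,\R)$ at the origin \cite{AS}. For $n=2$, both strata satisfy the Haagerup condition with $\psi=0$, so $\mu$ is an isomorphism.

For $n\ge3$, $\mu$ is an isomorphism over the open leaf. Over the origin it is the full assembly map of $SL(n,\R)$, by Theorem \ref{main}(b), and this map misses the class of the Kazhdan projection. By the five lemma, $\mu$ is not an isomorphism for this foliation. So the assumption on the isotropy groups cannot be dropped from Definition \ref{haag}.

\begin{thebibliography}{99}\small
\bibitem{AS1} I.~Androulidakis and G.~Skandalis. The holonomy groupoid of a singular foliation. {\em J. Reine Angew. Math.}, 626:1--37, 2009.
\bibitem{AS} I.~Androulidakis and G.~Skandalis. A Baum-Connes conjecture for singular foliations. {\em Ann. K-Theory}, 4(4), 2019. Numbering as in arXiv:1509.05862.
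\bibitem{Arv} W.~Arveson. Notes on extensions of $C^*$-algebras. {\em Duke Math. J.}, 44:329--355, 1977.
\bibitem{BP} C.~B\"onicke and V.~Proietti. Categorical approach to the Baum-Connes conjecture for \'etale groupoids. {\em J. Inst. Math. Jussieu}, 23, 2024.
\bibitem{BGHL} K.~A. Brix, J.~Gonzales, J.~B. Hume and X.~Li. On Hausdorff covers for non-Hausdorff groupoids. arXiv:2503.23203.
\bibitem{BD} U.~Bunke and B.~D\"unzinger. $E$-theory is compactly assembled. arXiv:2402.18228.
\bibitem{CEO} J.~Chabert, S.~Echterhoff and H.~Oyono-Oyono. Going-down functors, the K\"unneth formula, and the Baum-Connes conjecture. {\em Geom. Funct. Anal.}, 14:491--528, 2004.
\bibitem{Deb} C.~Debord. Longitudinal smoothness of the holonomy groupoid. {\em C. R. Math. Acad. Sci. Paris}, 351:613--616, 2013.
\bibitem{DEM} I.~Dell'Ambrogio, H.~Emerson and R.~Meyer. An equivariant Lefschetz fixed-point formula for correspondences. {\em Doc. Math.}, 19, 2014.
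\bibitem{GS} \'E.~Ghys and V.~Sergiescu. Sur un groupe remarquable de diff\'eomorphismes du cercle. {\em Comment. Math. Helv.}, 62:185--239, 1987.
\bibitem{GWY} S.~Gong, J.~Wu and G.~Yu. The Novikov conjecture, the group of volume preserving diffeomorphisms and Hilbert-Hadamard spaces. {\em Geom. Funct. Anal.}, 31, 2021.
\bibitem{Hig} N.~Higson. Bivariant $K$-theory and the Novikov conjecture. {\em Geom. Funct. Anal.}, 10:563--581, 2000.
\bibitem{HK} N.~Higson and G.~Kasparov. $E$-theory and $KK$-theory for groups which act properly and isometrically on Hilbert space. {\em Invent. Math.}, 144:23--74, 2001.
\bibitem{HKT} N.~Higson, G.~Kasparov and J.~Trout. A Bott periodicity theorem for infinite dimensional Euclidean space. {\em Adv. Math.}, 135:1--40, 1998.
\bibitem{KS} G.~Kasparov and G.~Skandalis. Groups acting properly on ``bolic'' spaces and the Novikov conjecture. {\em Ann. of Math.}, 158:165--206, 2003.
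\bibitem{KhS} M.~Khoshkam and G.~Skandalis. Regular representation of groupoid $C^*$-algebras and applications to inverse semigroups. {\em J. Reine Angew. Math.}, 546:47--72, 2002.
\bibitem{LeGall} P.-Y. Le Gall. Th\'eorie de Kasparov \'equivariante et groupo\"{\i}des. I. {\em $K$-Theory}, 16:361--390, 1999.
\bibitem{Mao} K.~Mao. A going-down principle for \'etale groupoids and the Baum-Connes conjecture. arXiv:2602.19787.
\bibitem{Mar} D.~Mart\'inez. A Baum-Connes assembly map for essential semigroup crossed products. arXiv:2606.24502.
\bibitem{MN} R.~Meyer and R.~Nest. The Baum-Connes conjecture via localisation of categories. {\em Topology}, 45:209--259, 2006.
\bibitem{Moh} O.~Mohsen. Blow-up groupoid of singular foliations. arXiv:2105.05201.
\bibitem{MW} P.~Muhly and D.~Williams. {\em Renault's equivalence theorem for groupoid crossed products}. NYJM Monographs 3, 2008.
\bibitem{Pal} R.~Palais. On the existence of slices for actions of non-compact Lie groups. {\em Ann. of Math.}, 73:295--323, 1961.
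\bibitem{Ren} J.~Renault. Topological amenability is a Borel property. {\em Math. Scand.}, 117:5--30, 2015.
\bibitem{Tu1} J.-L. Tu. La conjecture de Novikov pour les feuilletages hyperboliques. {\em $K$-Theory}, 16:129--184, 1999.
\bibitem{Tu2} J.-L. Tu. La conjecture de Baum-Connes pour les feuilletages moyennables. {\em $K$-Theory}, 17:215--264, 1999.
\end{thebibliography}

\end{document}
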